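# Almost every small perturbation of an incompressible flow mixes exponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that exponential mixing is typical among time-dependent incompressible flows on the torus. For $0<\varepsilon\le M$ we construct one random velocity field of size $\varepsilon$ which, added to any given Lipschitz flow of size $M$, almost surely produces an exponential mixer. No stationarity, periodicity or continuity in time is required of the given flow. The rate is of order $\varepsilon^2/M$, and no perturbation of this size achieves a better order. A single random constant serves for all diffusivities. The proof rests on a Feynman–Kac representation in which the given flow is kept deterministic, and on an $L^2$ contraction estimate for the two-point motion. Finally, we treat flows driven by an arbitrary deterministic rough path, using perturbations that are smooth in time.

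## 1. Introduction

We consider the advection–diffusion equation on $\mathbb T=\mathbb R^n/(2\pi\mathbb Z)^n$, $n\ge2$,

$$
d\theta+b\cdot\nabla\theta\,dt+\sum_{i=1}^d\beta_i\cdot\nabla\theta\,d\mathbf W^i=\kappa\Delta\theta\,dt. \tag{1.1}
$$

The vector fields $b(t,\cdot)$ and $\beta_i$ are divergence free, and $\mathbf W$ is a deterministic rough path. The rough term is absent except in Theorem 1.3.

The torus carries normalized Lebesgue measure, and scalars are real with mean zero. We write $\|\theta\|_s^2=\sum_{k\neq0}|k|^{2s}|\hat\theta_k|^2$, $\|\theta\|=\|\theta\|_0$, and $\|S\|_{s\to r}$ for operator norms. Let $S^\kappa_{s,t}$ be the solution operator of (1.1). We call the flow a *uniform mixer* if there are $\gamma,\kappa_0>0$ and $D<\infty$ such that

$$
\|S^\kappa_{0,t}\|_{1\to-1}\le De^{-\gamma t},\qquad \frac{\kappa}{\kappa_0}\|S^\kappa_{0,t}\|_{0\to0}\le De^{-\gamma t}\qquad\text{for all }t\ge0,\ \kappa\in[0,\kappa_0]. \tag{1.2}
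$$

The first bound is exponential mixing, uniformly in the diffusivity. The second gives dissipation in a time of order $\log(1/\kappa)$. For bounded Lipschitz velocities, neither the exponential decay at $\kappa=0$ nor the logarithmic time scale can be improved.

Many particular flows are known to mix exponentially. Our aim is to decide whether this behaviour is typical. Given an *arbitrary* flow $u$, is there an exponential mixer arbitrarily close to it? Does a small perturbation chosen at random, with no knowledge of $u$, produce one, and at what rate? We answer these questions in the class $L^\infty_tW^{1,\infty}_x$.

### 1.1. Literature review

Dolgopyat, Kaloshin and Koralov [DKK] deduced almost sure exponential mixing of stochastic flows from ergodicity of the two-point motion. This approach has been carried out for the stochastic Navier–Stokes equations [BBPS, CR], for the Kraichnan model [GY], and for i.i.d. velocity fields [BCG, CIS]. Random cellular flows were treated by hypocoercivity in [NS]. The estimates of [BBPS, CIS] are uniform in the diffusivity in the following sense: the random constant $D_\kappa$ depends on $\kappa$, but its moments are bounded independently of $\kappa$. Deterministic examples appear in [ELM, JZ]. These works concern specific flows or time-homogeneous Markov models.

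The closest result on typicality is due to DeWitt and Dolgopyat [DD], building on [ES]. They show that exponential mixing holds for a weak-$*$ open and dense set of laws of i.i.d. conservative diffeomorphisms. Stability of mixing estimates is also the subject of [ACF]. Bianchini and Zizza [BZ] study generic mixing and density of exponential mixers among BV fields, in a topology that does not control gradients. Generic rough shear flows are studied in [GG].

For transport noise that is white in time, the two-point correlation solves a closed parabolic equation, and energy methods apply [CDG, LTZ]. Such a noise is not a bounded perturbation of the velocity. To our knowledge, even the density of exponential mixers in $L^\infty_tW^{1,\infty}_x$ was not known.

Our starting point is the approach to rough parabolic equations in Bayer, Belomestny, Redmann, Riedel and Schoenmakers [BBRRS], which builds on [DOR, DFS, CLL]. There the driver is kept deterministic and the solution is written as an average over an auxiliary Brownian motion. Derivatives of the underlying flow are then bounded in a form that survives this average. We average in addition over the perturbation, and obtain estimates that hold for every driver.

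Three other ideas are borrowed.

- Products of averaged unitary operators go back to Furstenberg [F]. Non-stationary versions of his theorem for matrices are proved in [G, GK].
- Weighted Poincaré inequalities for the two-point function are used by Rowan [R].
- Varying the derivative of a flow while fixing a base point is part of the criterion in [BCG].

The main new step is a change of measure that moves all particles but one, and keeps the *entire trajectory* of that one fixed. It needs only one derivative of the background flow.

### 1.2. Outline of the paper and main results

Section 2 contains the stochastic representation and the estimates on $S^\kappa$ that follow from it. In Section 3 we show that each time step strictly contracts the two-point motion in $L^2$, whatever the background. Section 4 turns this into the following theorem. We put $\|u\|_{W^{1,\infty}}=\max(\sup|u|,\operatorname{Lip}u)$.

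**Theorem 1.1.** *Let $0<\varepsilon\le M$. There is a random divergence-free field $\xi$, a trigonometric polynomial in $x$ with $\sup_t\|\xi(t)\|_{C^2}\le\varepsilon$, whose law depends only on $n,\varepsilon,M$ and which has the following property. For every deterministic, measurable, divergence-free $u$ with $\sup_t\|u(t)\|_{W^{1,\infty}}\le M$, the field $b=u+\xi$ almost surely satisfies (1.2) with*

$$
\kappa_0=M,\qquad \gamma=c\,\frac{\varepsilon^2}{M},\qquad E\,D^{2n+1}\le C\Big(\frac M\varepsilon\Big)^4 .
$$

*The constants $c,C>0$ depend only on $n$.*

In Section 4.3 we show that the order of $\gamma$ is optimal among all perturbations.

**Theorem 1.2.** *Let $0<\varepsilon\le M$, and let $\xi$ be any random divergence-free field with $\sup_t\|\xi(t)\|_{C^2}\le\varepsilon$. There is a deterministic divergence-free $u$ with $\sup_t\|u(t)\|_{W^{1,\infty}}\le M$ such that, for $b=u+\xi$, almost surely*

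$$
\liminf_{t\to\infty}\frac1t\log\|S^0_{0,t}\|_{1\to-1}\ge-C(n)\frac{\varepsilon^2}M .
$$

The perturbation in Theorem 1.1 is irregular in time. If the background has more spatial regularity, the perturbation can be smooth, even when the background is only a distribution in time.

**Theorem 1.3.** *Fix smooth divergence-free $\beta_1,\dots,\beta_d$, an exponent $\alpha\in(1/3,1/2]$, numbers $M,\varepsilon>0$ and an integer $\nu\ge2$. There are $\gamma>0$, $C<\infty$ and a random divergence-free field $\xi\in C_b^\infty([0,\infty)\times\mathbb T)$ with $\|\xi\|_{C^\nu([0,\infty)\times\mathbb T)}\le\varepsilon$, such that the following holds.*

*Let $\mathbf W$ be any geometric $\alpha$-Hölder rough path with norm at most $M$ on every interval of length one. Let $u$ be any deterministic, measurable, divergence-free field with $\sup_t\|u(t)\|_{C^2}\le M$. Then (1.1) with $b=u+\xi$ almost surely satisfies (1.2) with $\kappa_0=1$ and $E\,D^{2n+1}\le C$.*

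Choosing one realization of $\xi$ gives a deterministic statement.

**Corollary 1.4.** *Uniform mixers are dense among the divergence-free fields in $L^\infty([0,\infty);W^{1,\infty}(\mathbb T))$, and also among those in $C_b^\infty([0,\infty)\times\mathbb T)$.*

**Remark 1.5.** The exceptional null set must depend on $u$, since $u$ could cancel a given realization of $\xi$. By Fubini's theorem, $u$ and $\mathbf W$ may be random if they are independent of $\xi$. Our perturbations are not periodic in time. We make no claim about generic time-periodic flows, or about the conjectures on generic finite tuples of diffeomorphisms discussed in [DD].

## 2. Stochastic representation

Throughout this section $b$ is fixed. Let $B$ be an $n$-dimensional Brownian motion, independent of $\xi$, and write $E_B$ for the expectation over $B$ alone.

### 2.1. The flow

Let $\varphi^\kappa_{s,t}$ be the flow of

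$$
dX_t=b(t,X_t)\,dt+\sum_i\beta_i(X_t)\,d\mathbf W^i_t+\sqrt{2\kappa}\,dB_t. \tag{2.1}
$$

Without the rough term, (2.1) is solved path by path, and its flow consists of volume-preserving bi-Lipschitz maps. The Feynman–Kac formula gives

$$
S^\kappa_{s,t}\theta=E_B\big[\theta\circ(\varphi^\kappa_{s,t})^{-1}\big],\qquad (S^\kappa_{s,t})^*g=E_B\big[g\circ\varphi^\kappa_{s,t}\big]. \tag{2.2}
$$

We identify maps of $\mathbb T$ with their lifts to $\mathbb R^n$ when convenient.

In the setting of Theorem 1.3, fix $\alpha'\in(1/3,\alpha)$ and put $p=1/\alpha'$. Let $\mathbf Z$ be the joint Stratonovich lift of $B$ and $\mathbf W$ constructed in [DOR]. Its restriction to $[s,t]$ is a function of the increments of $B$ on $[s,t]$.

Cut $[s,t]$ successively into maximal intervals on which $\|\mathbf Z\|_{p\text{-var}}\le1$, and let $N(\mathbf Z;[s,t])+1$ be the number of pieces. Let $\Psi_{s,t}$ be the flow of (2.1) with $b=0$. We use three known facts. The constants depend on $n,\beta,\alpha,\alpha',M$, but not on $s\geq0$ or $\kappa\in[0,1]$.

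* **(R1)** The $\alpha'$-Hölder norm of $\mathbf Z$ on $[s,s+1]$ has a bounded second moment, and $\mathbf Z$ depends continuously in probability on $\mathbf W$ [DOR].
* **(R2)** $E_B\exp(\lambda N(\mathbf Z;[s,s+1]))\le C_\lambda$ for every $\lambda>0$ [DOR, Corollary 23], [BBRRS, Lemma 3.2].
* **(R3)** If $\|\mathbf Z\|_{p\text{-var};[s,t]}\le1$, then $\|\Psi_{s,t}-\mathrm{id}\|_{C^3}\le C\|\mathbf Z\|_{p\text{-var};[s,t]}$ [BBRRS, Theorem 3.1]. Moreover, $\Psi$ depends continuously on $\mathbf Z$ in $C^3$, locally uniformly in time [FV, Chapter 11].

We define $\varphi^\kappa_{s,t}=\Psi_{s,t}\circ\tilde\varphi_{s,t}$, where $t\mapsto\tilde\varphi_{s,t}$ is generated by the vector field

$$
\tilde b(t,x)=D\Psi_{s,t}(x)^{-1}\,b(t,\Psi_{s,t}(x)). \tag{2.3}
$$

For smooth $W$ this is the usual flow of (2.1). By (R1) and (R3), approximating $\mathbf W$ by smooth paths gives convergence of the flows in $C^1$, in probability and locally uniformly in time. Hence $\varphi^\kappa$ is a volume-preserving flow. The operators (2.2) are the strong $L^2$ limits of the classical solution operators, and we take (2.2) as the meaning of (1.1).

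### 2.2. Regularity of the solution

**Lemma 2.1.** *In the settings of Theorems 1.1 and 1.3 there is a deterministic $\Gamma\ge1$, depending only on the stated bounds, such that for every realization of $\xi$, all $\kappa\in[0,1]$ and all $0\le t-s\le1$,*

$$
E_B\max\big(\operatorname{Lip}\varphi^\kappa_{s,t},\operatorname{Lip}(\varphi^\kappa_{s,t})^{-1}\big)\le\Gamma .
$$

*Proof.* Without the rough term, this is Gronwall's lemma. In the rough case, (R3) and (2.3) bound the Lipschitz constants of the flow and its inverse by a constant $C$ on each of the $N(\mathbf Z;[s,t])+1$ pieces. Their product is integrable by (R2). ∎

**Lemma 2.2.** *Let $\tau\in(0,1]$ and $\kappa,\kappa'\in(0,1]$. Then:*

1. *$\|S^\kappa_{s,t}\|_{0\to0}\le1$. If $t-s\le1$, then $\|S^\kappa_{s,t}\|_{1\to1}$ and $\|S^\kappa_{s,t}\|_{-1\to-1}$ are at most $\Gamma$. This also holds for $\kappa=0$.*
2. *$\|S^\kappa_{s,s+\tau}\|_{0\to1}$ and $\|S^\kappa_{s,s+\tau}\|_{-1\to0}$ are at most $\Gamma(2\kappa\tau)^{-1/2}$.*
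3. *$\|S^\kappa_{s,t}-S^{\kappa'}_{s,t}\|_{0\to0}\le\frac12|\log(\kappa/\kappa')|$ for all $s\le t$.*
4. *$\|S^\kappa_{s,t}-S^0_{s,t}\|_{1\to0}\le\Gamma^N\sqrt{\kappa N}$ if $t-s\le N\in\mathbb N$.*

*Proof.* Part 1 follows from (2.2), volume preservation and Lemma 2.1.

Put $\theta^\kappa_r=S^\kappa_{s,r}\theta$ and $g^\kappa_r=(S^\kappa_{r,t})^*g$. Suppose first that there is no rough term, or that $W$ is smooth. The energy inequalities are

$$
2\kappa\int_s^t\|\theta^\kappa_r\|_1^2\,dr\le\|\theta\|^2,\qquad 2\kappa\int_s^t\|g^\kappa_r\|_1^2\,dr\le\|g\|^2. \tag{2.4}
$$

Differentiating $\langle\theta^{\kappa'}_r,g^{\kappa}_r\rangle$ in $r$, the transport terms cancel and we obtain

$$
\langle(S^{\kappa'}_{s,t}-S^{\kappa}_{s,t})\theta,g\rangle=(\kappa-\kappa')\int_s^t\langle\nabla\theta^{\kappa'}_r,\nabla g^{\kappa}_r\rangle\,dr .
$$

By (2.4), the norm in part 3 is at most $|\kappa-\kappa'|/(2\sqrt{\kappa\kappa'})$. Subdividing the interval between $\kappa$ and $\kappa'$ and passing to the limit gives part 3. Taking $\kappa'=0$ gives instead

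$$
\|(S^\kappa_{s,t}-S^0_{s,t})\theta\|\le\Big(\frac\kappa2\int_s^t\|\theta^0_r\|_1^2\,dr\Big)^{1/2}. \tag{2.5}
$$

Part 3 and (2.4) pass to the rough limit by lower semicontinuity. So does (2.5), because the flows with $\kappa=0$ converge in $C^1$. Part 4 follows from (2.5) and part 1.

Finally, (2.4) gives an $r\in(s,s+\tau)$ with $\|\theta^\kappa_r\|_1\le(2\kappa\tau)^{-1/2}\|\theta\|$. Applying part 1 on $[r,s+\tau]$ proves the first bound in part 2. The second follows in the same way for the adjoint. ∎

## 3. Contraction of the two-point motion

Let $\mathcal H$ be the space of $F\in L^2(\mathbb T\times\mathbb T)$ with $\int F(x,y)\,dy=0$ for almost every $x$. For a random volume-preserving homeomorphism $\psi$, define the *two-point operator*

$$
PF(x,y)=E\,F(\psi x,\psi y).
$$

It maps $\mathcal H$ into itself, and volume preservation gives

$$
\|F\|^2-\|PF\|^2=\iint E\,|F(\psi x,\psi y)-PF(x,y)|^2\,dx\,dy. \tag{3.1}
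$$

We will bound the right-hand side from below by a multiple of $\|PF\|^2$.

### 3.1. Three auxiliary lemmas

Let $\mathcal K=\{e_i\}\cup\{e_i+e_j:i<j\}$. Let $V_1,\dots,V_m$ list the constant fields $e_i$ and the fields $v\cos(k\cdot x)$, $v\sin(k\cdot x)$, where $k\in\mathcal K$ and $v$ runs through an orthonormal basis of $k^\perp$. These fields are divergence free. We regard $V(x)$ as an $n\times m$ matrix.

Put $Q=[-\pi,\pi]^n$. For $z\in Q\setminus\{0\}$ and a map $f$ on $\mathbb R^n$, set

$$
\mathcal Jf(x,z)=\Big(f(x),\ \frac{f(x+z)-f(x)}{|z|}\Big).
$$

We write $|x-y|$ for the distance on $\mathbb T$. Every $y\ne x$ can be written as $x+z$ with $z\in Q\setminus\{0\}$ and $|z|=|x-y|$.

**Lemma 3.1.** *The $2n\times m$ matrices $\mathcal JV(x,z)$ are uniformly bounded and have rank $2n$. Their smallest singular values are at least some $\lambda=\lambda(n)\in(0,1]$.*

*Proof.* Write $z=se$ with $|e|=1$. The matrix extends continuously to $s=0$, where its lower block is $DV(x)e$. By compactness it suffices to prove full rank for every $s\geq0$.

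Suppose that $(p_1,p_2)\in\mathbb R^{2n}$ annihilates all columns. The constant fields give $p_1=0$. Assume $p_2\ne0$. The elements of $\mathcal K$ that are not parallel to $p_2$ generate $\mathbb Z^n$. For each of them there is a basis vector $v\perp k$ with $p_2\cdot v\ne0$.

If $s>0$, it follows that $e^{ik\cdot z}=1$ for all such $k$, so $z\in(2\pi\mathbb Z)^n$. If $s=0$, it follows that $k\cdot e=0$ for all such $k$, so $e=0$. Both are impossible. ∎

**Lemma 3.2.** *Let $L:\mathbb R^m\to\mathbb R^l$ be linear and onto, with $m>l$, norm at most $\Lambda$ and smallest singular value at least $\lambda$. Let $G$ be defined on the ball $\{|a|\le r\}$, with $\operatorname{Lip}(G-L)\le\lambda/2$. If $a$ is uniform on this ball, then the law of $G(a)$ dominates $c$ times the uniform law on the ball of radius $\lambda r/8$ about $G(0)$. Here $c=c(m,\lambda,\Lambda)>0$.*

*Proof.* Let $L^+$ be the right inverse of $L$ with range $(\ker L)^\perp$. Fix $a''\in\ker L$ with $|a''|\le r/4$, and a point $w$ with $|w-G(0)|\le\lambda r/8$. The map

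$$
a'\mapsto L^+\big(w-(G-L)(a'+a'')\big)
$$

is a contraction of the ball of radius $r/2$ in $(\ker L)^\perp$ into itself. Its fixed point solves $G(a'+a'')=w$.

Thus $G$ maps each of these slices over the target ball. Since $\operatorname{Lip}G\le\Lambda+\lambda$, the preimage in a slice of a Borel subset $A$ of the target ball has measure at least $(\Lambda+\lambda)^{-l}|A|$. Integrating over $a''$ proves the claim. ∎

The last lemma is a nonlocal Hardy inequality. Its proof is given in Appendix A.

**Lemma 3.3.** *For $x\in\mathbb T$ and $0<\varrho\le1/2$, put*

$$
I^x_\varrho(g)=\int_{\mathbb T}\ \operatorname*{avg}_{|w|\le\varrho|x-y|}|g(y+w)-g(y)|^2\,dy ,
$$

*where $\operatorname{avg}$ is the average over the indicated ball in $\mathbb R^n$. Then $I^x_\varrho(g)\ge c(n)\,\varrho^2\|g\|^2$ for every mean-zero $g\in L^2(\mathbb T)$.*

### 3.2. Lipschitz backgrounds

In this subsection $c$ and $C$ depend only on $n$. Rescaling time multiplies $M$, $\varepsilon$, $\kappa$ and $\gamma$ by the same factor. We may therefore assume that $M=\delta$, where $\delta=\delta(n)\le1$ is chosen below.

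Take $K\ge1$ with $\|Va\|_{C^2}\le K|a|$ for all $a\in\mathbb R^m$. Let $R=R(n)\geq1$, also chosen below, and let $\Theta$ be the nearest-point projection of $\mathbb R^m$ onto the ball of radius $R+1$. With $Y$ an $m$-dimensional Brownian motion independent of $B$, define

$$
\xi(t,x)=\eta\,V(x)\,\Theta(Y_t-Y_k)\quad\text{for }t\in[k,k+1),\qquad \eta=\frac{\varepsilon}{K(R+1)}. \tag{3.2}
$$

Then $\|\xi(t)\|_{C^2}\le\varepsilon\le\delta$.

**Proposition 3.4.** *One can choose $R$ and $\delta$ so that the following holds. If $\sup_t\|u(t)\|_{W^{1,\infty}}\le\delta$ and $\kappa\in[0,\delta]$, then for every $k\ge0$ the two-point operator of $\varphi^\kappa_{k,k+1}$ has norm at most $e^{-c\varepsilon^2}$ on $\mathcal H$.*

*Proof.* We may take $k=0$. Write $\psi=\varphi^\kappa_{0,1}$, a measurable function of the paths $(Y,B)$. Fix a Borel representative of $F\in\mathcal H$, and a point $x$ for which $g=PF(x,\cdot)$ is square integrable with mean zero. Put

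$$
\Phi(Y,B)=\int|F(\psi x,\psi y)-g(y)|^2\,dy .
$$

We will show that

$$
E\,\Phi\ge c\,\eta^2\|g\|^2. \tag{3.3}
$$

Integrating over $x$ and using (3.1) then gives $\|F\|^2\ge(1+c\eta^2)\|PF\|^2$, which proves the proposition.

*Step 1: a shift that fixes the trajectory of $x$.* Let $x_t=\varphi^\kappa_{0,t}(x)$ and $\tilde x_t=x_t-\sqrt{2\kappa}B_t$. The path $\tilde x$ is $2\delta$-Lipschitz. Let $\Pi(x')$ be the orthogonal projection onto $\ker V(x')$. It is smooth in $x'$ because $V$ has full rank. For $a\in\mathbb R^m$ with $|a|\le1$, set

$$
h^a_t=t\,\Pi(\tilde x_t)a,\qquad \hat h^a_t=-\frac{\eta}{\sqrt{2\kappa}}\,V(x_t)h^a_t\,\mathbf 1_{\{|B_t|\le R\}},
$$

with $\hat h^a=0$ if $\kappa=0$. Both processes are adapted and linear in $a$. We have $|h^a_t|\le1$ and $|\dot h^a_t|\le C$. Since $V(\tilde x_t)h^a_t=0$, we also have $|\hat h^a_t|\le\eta KR\le1$. These bounds do not depend on $R$ or $\delta$.

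Define

$$
Y^a=Y+h^a,\qquad B^a=B+\int_0^\cdot\hat h^a_t\,dt,
$$

$$
\rho_a=\exp\Big(-\int_0^1\dot h^a\cdot dY-\int_0^1\hat h^a\cdot dB-\frac12\int_0^1\big(|\dot h^a|^2+|\hat h^a|^2\big)\,dt\Big).
$$

By Girsanov's theorem, $E[\rho_a\,\Phi(Y^a,B^a)]=E\,\Phi$. The sum of the two stochastic integrals equals $a\cdot J$ for a random vector $J$ with $E|J|^2\le C$. Choose $R$ so large that the event

$$
\mathcal A=\Big\{\sup_{t\le1}|Y_t|\le R,\ \ \sup_{t\le1}|B_t|\le R,\ \ |J|\le R\Big\}
$$

has probability at least $1/2$. On $\mathcal A$ we have $\rho_a\ge c$. Hence

$$
E[\mathbf 1_{\mathcal A}\,\Phi(Y^a,B^a)]\le C\,E\,\Phi. \tag{3.4}
$$

Let $\psi_a$ be the time-one map for the paths $(Y^a,B^a)$. On $\mathcal A$ the cutoff $\Theta$ is inactive for both $Y$ and $Y^a$, and

$$
\eta V(x_t)h^a_t+\sqrt{2\kappa}\,\hat h^a_t=0 .
$$

So $x_t$ also solves the shifted equation, and $\psi_ax=\psi x$ by uniqueness.

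Put $\sigma_a=\psi^{-1}\circ\psi_a$ and $f=F(\psi x,\cdot)$. The map $\sigma_a$ preserves volume, and

$$
g\circ\sigma_a-g=(g-f\circ\psi)\circ\sigma_a+(f\circ\psi_a-g).
$$

On $\mathcal A$ the squared norms of the two terms are $\Phi(Y,B)$ and $\Phi(Y^a,B^a)$. Therefore (3.4) gives

$$
E\big[\mathbf 1_{\mathcal A}\,\|g\circ\sigma_a-g\|^2\big]\le C\,E\,\Phi. \tag{3.5}
$$

*Step 2: the shift moves every other point.* Work on $\mathcal A$, and let $y=x+z$ with $z\in Q\setminus\{0\}$. Write the trajectory of $y$ under the shifted flow as $x_t+z^a_t$. The additive noise cancels, leaving

$$
\dot z^a_t=u(t,x_t+z^a_t)-u(t,x_t)+\eta\big(V(x_t+z^a_t)-V(x_t)\big)(Y_t+h^a_t),\qquad z^a_0=z. \tag{3.6}
$$

The right-hand side is $2\delta$-Lipschitz in $z^a_t$ and vanishes at zero. Thus $|z^a_t-z|\le C\delta|z|$. Also, $x_t$ and $\tilde x_t$ stay within $CR\sqrt\delta$ of $x$. Since $V$ and $\Pi$ are smooth,

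$$
\big(V(x_t+z^a_t)-V(x_t)\big)\Pi(\tilde x_t)=|z|\big(L+O(R\sqrt\delta)\big),\qquad L=\frac{V(x+z)-V(x)}{|z|}\,\Pi(x).
$$

Subtract the equations (3.6) for two parameters $a,a'$. The terms containing $u$ contribute at most $\delta|z^a_t-z^{a'}_t|$, because *both equations contain the same path $x_t$*. Gronwall's lemma yields

$$
z^a_1-z^{a'}_1=\frac{\eta|z|}2\Big(L(a-a')+O(R\sqrt\delta)\,|a-a'|\Big).
$$

Now $\sigma_ay=\psi^{-1}(x_1+z_1^a)$ and $\operatorname{Lip}(\psi^{-1}-\mathrm{id})\le C\delta$. It follows that

$$
G(a)=\frac{2(\sigma_ay-y)}{\eta|z|}
$$

satisfies $G(0)=0$ and $\operatorname{Lip}(G-L)\le CR\sqrt\delta$. Choose $\delta$ so that this is at most $\lambda/2$.

By Lemma 3.1, for each $w\in\mathbb R^n$ there is an $a$ with $\mathcal JV(x,z)a=(0,w)$ and $|a|\le|w|/\lambda$. This $a$ lies in $\ker V(x)$, so $La=w$. Hence $L$ is onto, with smallest singular value at least $\lambda$. Lemma 3.2 now gives, with $\varrho=\lambda\eta/16$,

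$$
\operatorname*{avg}_{|a|\le1}|g(\sigma_ay)-g(y)|^2\ge c\operatorname*{avg}_{|w|\le\varrho|x-y|}|g(y+w)-g(y)|^2 .
$$

*Step 3: conclusion.* Integrate the last inequality over $y$ and apply Lemma 3.3. On $\mathcal A$ we obtain

$$
\operatorname*{avg}_{|a|\le1}\|g\circ\sigma_a-g\|^2\ge c\,\eta^2\|g\|^2 .
$$

Together with (3.5) and $\mathbb P(\mathcal A)\ge1/2$, this proves (3.3). ∎

### 3.3. Rough backgrounds

For a rough background the path $\tilde x$ is too irregular for the shift above. We use the higher derivative bounds (R3) instead.

Fix a smooth $\chi\ge0$ with compact support in $(0,1)$ and $\int\chi=1$. Let $a_0,a_1,\dots$ be independent and uniform on the ball of radius $r$ in $\mathbb R^m$. Put

$$
\xi(t,x)=\tau^{-1}\chi(t/\tau-k)\,V(x)\,a_k\qquad\text{for }t\in[k\tau,(k+1)\tau]. \tag{3.7}
$$

**Proposition 3.5.** *In the setting of Theorem 1.3 there are $\tau,r_0\in(0,1]$, depending only on $n,\beta,\alpha,M$, with the following property. For each $r\in(0,r_0]$ there is $\mu>0$ such that the two-point operator of $\varphi^\kappa_{k\tau,(k+1)\tau}$ has norm at most $e^{-\mu}$ on $\mathcal H$. The number $\mu$ does not depend on $k$, on $\kappa\in[0,1]$, or on $u$ and $\mathbf W$.*

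*Proof.* We may take $k=0$. By (R1), the event $\mathcal B=\{\|\mathbf Z\|_{p\text{-var};[0,\tau]}\le C\tau^{\alpha'}\}$ has probability at least $1/2$ for a suitable $C$. Fix a path $B$ in $\mathcal B$, and write $\psi_a=\varphi^\kappa_{0,\tau}$ for the map with $a_0=a$.

For small $\tau$, (R3) gives $\|\Psi_{0,t}-\mathrm{id}\|_{C^3}\le C\tau^{\alpha'}$ for $t\le\tau$. The field (2.3) therefore satisfies $\int_0^\tau\|\tilde b(t)\|_{C^2}\,dt\le C(\tau+r)$. So the maps $T_{t,t'}$ of its flow are within $C(\tau+r)$ of the identity in $C^2$. By variation of constants,

$$
\partial_{a^j}T_{0,\tau}(x)=\int_0^\tau\Big[DT_{t,\tau}\,(D\Psi_{0,t})^{-1}\,(V_j\circ\Psi_{0,t})\Big](T_{0,t}x)\ \tau^{-1}\chi(t/\tau)\,dt .
$$

Since $\psi_a=\Psi_{0,\tau}\circ T_{0,\tau}$, we conclude that

$$
\|\psi_a-\mathrm{id}\|_{C^1}+\max_j\|\partial_{a^j}\psi_a-V_j\|_{C^1}\le C(\tau^{\alpha'}+r).
$$

Choose $\tau$ and $r_0$ so small that $\operatorname{Lip}\psi_0\le2$, and that the derivative of $a\mapsto\mathcal J\psi_a(x,z)$ is within $\lambda/2$ of $\mathcal JV(x,z)$ for all $x,z$.

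Put $r'=\lambda r/16$. By Lemmas 3.1 and 3.2, the law of $(\psi_ax,\psi_ay-\psi_ax)$ dominates a constant multiple of the uniform law on the product of balls

$$
B(\psi_0x,r')\times B(\psi_0y-\psi_0x,\ r'|x-y|).
$$

Let $\varrho=r'/8$ and $y'=y+w$ with $|w|\le\varrho|x-y|$. Then $|x-y'|$ is within a factor two of $|x-y|$, and $|\psi_0y-\psi_0y'|\le r'|x-y|/4$. The second balls for $y$ and for $y'$ therefore both contain the ball of radius $r'|x-y|/4$ about $\psi_0y-\psi_0x$. Consequently the laws of $(\psi_ax,\psi_ay)$ and $(\psi_ax,\psi_ay')$ have a common minorant of mass at least $c>0$.

Let $P_B$ be the two-point operator obtained by averaging over $a$ only. Let $v(x,y)$ be the variance of $F(\psi_ax,\psi_ay)$. Integrating against the common minorant gives

$$
c\,|P_BF(x,y)-P_BF(x,y')|^2\le2v(x,y)+2v(x,y').
$$

Average over $w$ and integrate over $y$. Since $|x-y'|$ and $|x-y|$ are comparable, we get

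$$
I^x_\varrho\big(P_BF(x,\cdot)\big)\le C\int v(x,y)\,dy .
$$

Lemma 3.3 and (3.1) yield $\|P_B\|^2\le(1+c\varrho^2)^{-1}$ on $\mathcal B$. Off $\mathcal B$ we have $\|P_B\|\le1$. Since $P=E_BP_B$, the claim follows. ∎

## 4. Rates of mixing

### 4.1. One constant for all diffusivities

The passage from a two-point estimate to almost sure mixing goes back to [DKK]. Part 3 of Lemma 2.2 lets us take the supremum over $\kappa$ inside the expectation.

**Proposition 4.1.** *Let $\tau,\kappa_0,\mu\in(0,1]$, and assume the conclusion of Lemma 2.1. Suppose that for each $\kappa\in[0,\kappa_0]$ the maps $\varphi^\kappa_{k\tau,(k+1)\tau}$, $k\ge0$, are independent, and that their two-point operators have norm at most $e^{-\mu}$ on $\mathcal H$. Put $q=2n+1$. Then (1.2) holds almost surely with*

$$
\gamma=\frac{\mu}{2q\tau},\qquad E\,D^q\le C\mu^{-2},
$$

*where $C$ depends only on $n,\tau,\kappa_0,\Gamma$.*

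*Proof.* Fix $N\ge1$ and write $S^\kappa=S^\kappa_{\tau,N\tau}$. Let $P_k$ be the two-point operator of the $k$-th step. For mean-zero $\theta$ and $g$, the representation (2.2), Jensen's inequality and independence give

$$
E\langle S^\kappa\theta,g\rangle^2\le\langle\theta\otimes\theta,\ P_1\cdots P_{N-1}(g\otimes g)\rangle\le e^{-\mu(N-1)}\|\theta\|^2\|g\|^2 .
$$

Apply this to the real Fourier basis, and bound the operator norm by the Hilbert–Schmidt norm. Since $\sum_{k\ne0}|k|^{-2n}<\infty$, we obtain $E\|S^\kappa\|^2_{n\to-n}\le Ce^{-\mu N}$. Interpolation with $\|S^\kappa\|_{0\to0}\le1$ gives

$$
E\|S^\kappa\|_{1\to-1}^{2n}\le Ce^{-\mu N}. \tag{4.1}
$$

For $\ell\ge0$, let $f(\ell)=\|S^\kappa\|_{1\to-1}$ with $\kappa=\kappa_0e^{-\ell}$. By Lemma 2.2, $f$ takes values in $[0,1]$ and is $\frac12$-Lipschitz. Thus $f\ge f(\ell)/2$ on $[\ell,\ell+f(\ell)]$. For every $\ell_*>0$ it follows that

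$$
\sup_{[0,\ell_*]}f^{q}\le4^n\int_0^{\ell_*+1}f(\ell)^{2n}\,d\ell. \tag{4.2}
$$

Take $\ell_*=C_1N$, with $C_1=C_1(\Gamma)$ so large that $\Gamma^N\sqrt N\,e^{-\ell_*/2}\le e^{-N}$ for all $N\geq1$. For $\kappa<\kappa_0e^{-\ell_*}$, part 4 of Lemma 2.2 gives

$$
\|S^\kappa\|_{1\to-1}\le\|S^0\|_{1\to-1}+e^{-N}.
$$

Combining this with (4.1) and (4.2), we find that $A_N=\sup_{\kappa\in[0,\kappa_0]}\|S^\kappa_{\tau,N\tau}\|_{1\to-1}$ satisfies

$$
E\,A_N^q\le CNe^{-\mu N}. \tag{4.3}
$$

For $(N+1)\tau\le t<(N+2)\tau$, factor

$$
S^\kappa_{0,t}=S^\kappa_{(N+1)\tau,t}\ S^\kappa_{N\tau,(N+1)\tau}\ S^\kappa_{\tau,N\tau}\ S^\kappa_{0,\tau}.
$$

Parts 1 and 2 of Lemma 2.2 give

$$
\|S^\kappa_{0,t}\|_{1\to-1}\le\Gamma^3A_N,\qquad \kappa\|S^\kappa_{0,t}\|_{0\to0}\le\frac{\Gamma^2A_N}{2\tau}.
$$

For $t<2\tau$ both operator norms are at most one. So (1.2) holds with $D=C\big(1+\sup_Ne^{\gamma\tau N}A_N\big)$. By (4.3),

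$$
E\,D^q\le C+C\sum_{N\ge1}Ne^{-\mu N/2}\le C\mu^{-2}.\qquad∎
$$

### 4.2. Proof of Theorems 1.1 and 1.3

For Theorem 1.1, normalize $M=\delta$ and use the field (3.2). Different steps depend on disjoint increments of $(Y,B)$, so they are independent. By Proposition 3.4, we can apply Proposition 4.1 with $\tau=1$, $\kappa_0=\delta$, $\mu=c\varepsilon^2$ and $\Gamma=e^{2\delta}$. Undoing the rescaling of time gives $\gamma=c\varepsilon^2/M$ and $E\,D^q\le C(M/\varepsilon)^4$.

For Theorem 1.3, use the field (3.7) with $\tau$ from Proposition 3.5. Take $r\le r_0$ so small that $\|\xi\|_{C^\nu}\le\varepsilon$. The $k$-th step depends only on $a_k$ and on the increments of $B$ in that step. Lemma 2.1 and Propositions 3.5 and 4.1 complete the proof. ∎

The same contraction shows that the particle trajectories are chaotic.

**Corollary 4.2.** *Under the assumptions of Proposition 4.1, almost surely and for almost every $x$,*

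$$
\liminf_{N\to\infty}\frac1{N\tau}\log|D\varphi^0_{0,N\tau}(x)|\ge\gamma .
$$

*Proof.* Write $\varphi=\varphi^0_{0,N\tau}$, and let $v_s$ be the measure of a ball of small radius $s$. The function $F=\mathbf 1_{\{|x-y|<s\}}-v_s$ lies in $\mathcal H$ and has $\|F\|^2\le v_s$. The bound on $\langle F,P_0\cdots P_{N-1}F\rangle$ gives

$$
E\int v_s^{-1}\,\big|\{y:|x-y|<s,\ |\varphi x-\varphi y|<s\}\big|\,dx\le e^{-\mu N}+v_s .
$$

For almost every $x$, the map $\varphi$ is differentiable at $x$ with $|D\varphi(x)|\ge1$. At such points the lower limit of the integrand as $s\to0$ is at least $|D\varphi(x)|^{-n}$. Fatou's lemma gives $E\int|D\varphi|^{-n}dx\le e^{-\mu N}$. Since $n\gamma\tau<\mu$, the Borel–Cantelli lemma applies. ∎

### 4.3. Optimality of the rate

*Proof of Theorem 1.2.* Rescale time so that $M=1$. Let $T=\pi\sqrt n$, and let $U_0,U_1,\dots$ be independent and uniform on $Q$. Define

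$$
u(t,x)=U_k/T\qquad\text{for }t\in[kT,(k+1)T).
$$

Then $\|u(t)\|_{W^{1,\infty}}\le1$. We first fix a realization of $\xi$ and average over $(U_k)$. All implicit constants depend only on $n$.

Fix $x$, and put $x_t=\varphi^0_{0,t}(x)$ and $J_k=D\varphi^0_{0,kT}(x)$. Since $Du=0$,

$$
J_{k+1}=\big(I+A_k+O(\varepsilon^2)\big)J_k,\qquad A_k=\int_{kT}^{(k+1)T}D\xi(t,x_t)\,dt=O(\varepsilon).
$$

For $k\ge1$ and $t\in[kT,(k+1)T]$,

$$
x_t=x_{(k-1)T}+U_{k-1}+(t/T-k)U_k+O(\varepsilon).
$$

Let $\tilde A_k$ be defined like $A_k$, but with this $O(\varepsilon)$ term dropped from $x_t$. Then $A_k=\tilde A_k+O(\varepsilon^2)$. The variable $U_{k-1}$ is uniform on the torus and $D\xi(t,\cdot)$ has mean zero, so

$$
E[\tilde A_k\mid U_0,\dots,U_{k-2}]=0 .
$$

Using $J_{k-1}=(I+O(\varepsilon))J_k$, we obtain in the Hilbert–Schmidt norm

$$
|J_{k+1}|^2=|J_k|^2+2\operatorname{tr}\big(J_{k-1}^\top\tilde A_kJ_{k-1}\big)+O(\varepsilon^2)|J_k|^2 .
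$$

The matrix $J_{k-1}$ depends only on $U_0,\dots,U_{k-2}$, so the middle term has mean zero. Iterating and integrating over $x$ gives $E\|D\varphi^0_{0,kT}\|^2_{L^2}\le Ce^{C\varepsilon^2k}$.

By the Borel–Cantelli lemma, and Gronwall's lemma for intermediate times, almost every sequence $(U_k)$ satisfies

$$
\limsup_{t\to\infty}\frac1t\log\|D\varphi^0_{0,t}\|_{L^2}\le C\varepsilon^2. \tag{4.4}
$$

By Fubini's theorem we can fix one sequence $(U_k)$ for which (4.4) holds for almost every $\xi$. This defines $u$.

Finally, let $g(x)=\sqrt2\cos x_1$ and $\theta=g\circ\varphi^0_{0,t}$. Then $S^0_{0,t}\theta=g$, and therefore

$$
1=\|g\|_{-1}\le\|S^0_{0,t}\|_{1\to-1}\|\theta\|_1\le\sqrt2\,\|S^0_{0,t}\|_{1\to-1}\|D\varphi^0_{0,t}\|_{L^2}.
$$

Together with (4.4), this proves the theorem. ∎

## Appendix A. Proof of Lemma 3.3

We may take $x=0$. Write $|y|$ for the distance to $0$ and $I_\varrho=I^0_\varrho(g)$. Constants depend only on $n$.

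### A.1. Reduction to $\varrho=1/2$

Let $l=\lceil1/\varrho\rceil\le2/\varrho$. For $|w|\le|y|/2$, put $w'=w/l$ and $y_j=y+jw'$. Then

$$
|g(y+w)-g(y)|^2\le l\sum_{j=0}^{l-1}|g(y_j+w')-g(y_j)|^2 .
$$

We have $|y|/2\le|y_j|\le3|y|/2$, and hence $|w'|\le\varrho|y_j|$. In the variables $(y_j,w')$,

$$
|y|^{-n}\,dw\,dy=l^n|y|^{-n}\,dw'\,dy_j\le C(\varrho|y_j|)^{-n}\,dw'\,dy_j .
$$

Each of the $l$ summands therefore contributes at most $CI_\varrho$, and

$$
I_{1/2}\le C\,l^2I_\varrho\le C\varrho^{-2}I_\varrho. \tag{A.1}
$$

### A.2. Dyadic decomposition

Let $\Omega_0=\{|y|>1/2\}$ and $\Omega_j=\{2^{-j-1}<|y|<2^{-j+1}\}$ for $j\ge1$. These open sets cover $\mathbb T\setminus\{0\}$ with overlap at most two. They are connected because $n\ge2$. Let $m_j$ be the mean of $g$ on $\Omega_j$, and put

$$
\mathcal E_j=2^{jn}\iint_{y,y'\in\Omega_j,\ |y-y'|\le2^{-j-2}}|g(y)-g(y')|^2\,dy\,dy' .
$$

Then $\sum_j\mathcal E_j\le CI_{1/2}$. We claim that

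$$
\int_{\Omega_j}|g-m_j|^2\le C\,\mathcal E_j. \tag{A.2}
$$

To see this, cover $\Omega_j$ by finitely many open subsets of diameter at most $2^{-j-2}$. On each subset, the squared $L^2$ distance of $g$ from its mean is at most $C\mathcal E_j$. Means on intersecting subsets can be compared on the intersection. The intersection graph is connected because $\Omega_j$ is connected, and (A.2) follows. The constant is uniform in $j$, since the sets $\Omega_j$, $j\ge1$, are dilates of one another.

Applying (A.2) on $\Omega_j\cap\Omega_{j-1}$, which has measure at least $c2^{-jn}$, gives

$$
2^{-jn}|m_j-m_{j-1}|^2\le C(\mathcal E_j+\mathcal E_{j-1}).
$$

Moreover,

$$
2^{-jn/2}|m_j-m_0|\le\sum_{i=1}^j2^{-(j-i)n/2}\ 2^{-in/2}|m_i-m_{i-1}| .
$$

Young's convolution inequality yields $\sum_j2^{-jn}|m_j-m_0|^2\le C\sum_j\mathcal E_j$. Since $g$ has mean zero,

$$
\|g\|^2\le\int|g-m_0|^2\le2\sum_j\Big(\int_{\Omega_j}|g-m_j|^2+|\Omega_j|\,|m_j-m_0|^2\Big)\le C\,I_{1/2}.
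$$

Together with (A.1), this proves the lemma. ∎
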